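\documentclass[11pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[a4paper,hmargin=3cm,vmargin=3.2cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\bC}{\mathbb C}
\newcommand{\bD}{\mathbb D}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bE}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\fc}{\mathfrak c}
\newcommand{\cT}{\mathcal T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\Finv}{\mathcal F_{\sf inv}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,{\rm d}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{The random Weierstrass zeta function without moment assumptions.
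Existence, uniqueness, minimal growth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study meromorphic functions that have simple poles with unit residues at a
stationary planar point process and become stationary after subtracting a
multiple of $\bar z$. With no assumption on the process, we show that such a
function of finite order exists if and only if the conditional intensity is finite
and the increments of the Coulomb force are tight. It is then the random
Weierstrass zeta function of Sodin, Wennman and Yakir, up to an additive constant.
The Nevanlinna characteristic $\cT$ of every other solution satisfies
$\int^\infty \frac{\log R}{\log\cT(R)}\frac{{\rm d}R}{R}<\infty$, and this
integral test is exact. As a special case we obtain the exact growth threshold
for measurable entire functions on every free probability-preserving action.
\end{abstract}

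\section{Introduction and overview}

Let $\La$ be a stationary point process in $\bC$ with counting measure $n_\La$.
We realize it on a standard probability space $(\Omega,\mathcal F,\bP)$ with a Borel
measure-preserving action $(T_a)_{a\in\bC}$, so that $\La(T_a\omega)=\La(\omega)-a$.
The space may carry more randomness than $\La$. A random function $V$ is
\emph{stationary} if, for each $a$, almost surely $V_{T_a\omega}=V_\omega(\cdot+a)$.

A \emph{solution} for $\La$ is a random meromorphic function $f$ whose poles are
the points of $\La$, all simple with residue one, such that
\[
V(z)=f(z)-\pi c\bar z
\]
is stationary for some invariant real random variable $c$. Thus $V$ is an electric
field of the charges $\La$ in a uniform background of density $c$. Solutions
always exist, but they may grow very fast. This leads to the following question.

\begin{question}\label{q}
Which stationary point processes have a solution of moderate growth, and how slowly
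can the solutions for the remaining ones grow?
\end{question}

Sodin, Wennman and Yakir \cite{SWY} treated the square-integrable case. Assuming
$\bE[n_\La(\bD)^2]<\infty$, they constructed a random analogue $\zeta_\La$ of the
Weierstrass zeta function. Their main result, \cite[Theorem~5.1]{SWY}, says that
$\zeta_\La-\Psi$ is a solution for some random constant $\Psi\in L^2$ if and only if
$\sum_{1\le|\la|\le R}\la^{-1}$ converges in $L^2$, and also if and only if the
spectral measure $\rho_\La$ satisfies
\begin{equation}\label{eq:SC}
\int_{0<|\xi|\le1}\frac{{\rm d}\rho_\La(\xi)}{|\xi|^2}<\infty .
\end{equation}

Here we answer Question~\ref{q} without moment assumptions on $\La$, on $\Psi$, or
on the field. Let $\fc=\pi^{-1}\bE[n_\La(\bD)\mid\Finv]\in[0,\infty]$ be the
conditional intensity. When $\fc<\infty$, we show that $\zeta_\La$ is still defined,
and we put
\begin{equation}\label{eq:H}
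H_a=\zeta_\La(a)-\zeta_\La(0)-\pi\fc\bar a
=\lim_{R\to\infty}\sum_{|\la|\le R}\Bigl(\frac1{a-\la}+\frac1\la\Bigr)-\pi\fc\bar a ,
\end{equation}
with convergence in probability. This is the difference between the Coulomb forces
at $a$ and at $0$. We measure growth by the Nevanlinna characteristic $\cT(R,f)$ and
by the integral
\[
I(f)=\int_2^\infty\frac{\log R}{\log\bigl(2+\cT(R,f)\bigr)}\,\frac{{\rm d}R}{R}.
\]
It diverges for every $f$ of finite order, and even when
$\cT(R,f)\le\exp(\log^2R\,\log\log R)$. By Theorem~\ref{thm:exist}, for
\emph{every} stationary point process the following are equivalent:
\begin{enumerate}
\item[(i)] $\fc<\infty$ almost surely, and the family $(H_a)_{a\in\bC}$ is tight.
\item[(ii)] $\fc<\infty$ almost surely, and $\zeta_\La(z)-\Psi-\pi\fc\bar z$ is
stationary for some finite random constant $\Psi$.
\item[(iii)] There is a solution with $I(f)=\infty$ almost surely.
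\end{enumerate}
Every solution as in (iii) equals $\zeta_\La$ up to an additive constant
(Theorem~\ref{thm:unique}). In particular, finiteness of the conditional intensity
and the identity $c=\fc$ are consequences of the growth bound.

The integral test cannot be improved. Suppose that $\fc<\infty$ and that (i) fails,
as happens for the Poisson process. For a non-decreasing function
$h\colon[1,\infty)\to[1,\infty)$, Corollary~\ref{cor:exact} shows that a solution
with $\log(2+\cT(R,f))=O(h(\log R))$ exists if and only if
\begin{equation}\label{eq:h}
\int_1^\infty\frac{t\dd t}{h(t)}<\infty .
\end{equation}
For non-periodic processes this solution is a function of $\La$ alone.

We also extend the $L^2$ equivalence of \cite{SWY} between convergence of the
reciprocal sums and existence of the field to all $L^p$, $1\le p<\infty$
(Theorem~\ref{thm:Lp}). It fails for $p<1$. The example in
Section~\ref{s:examples} shows that (i) is strictly weaker than \eqref{eq:SC},
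even for uniformly separated processes. So the informal remark in \cite{SWY}, that all
solutions are exotic when \eqref{eq:SC} fails, holds once \eqref{eq:SC} is replaced
by (i). We do not treat dimensions $d\ge3$.

\paragraph{Related work.}
Huesmann and Lebl\'e \cite{HL} identified \eqref{eq:SC} with finiteness of the
regularized Coulomb energy and with a quantitative form of hyperuniformity.
Slutsky, Sodin and Wennman \cite{SSW,SSW2} proved equivariant Mittag-Leffler and
Weierstrass theorems for all non-periodic configurations, without growth bounds.

For $\La=\emptyset$ and $c=0$, solutions are the measurable entire functions of
Weiss \cite{Weiss}, who asked how slowly they can grow. Buhovsky, Gl\"ucksam, Logunov
and Sodin \cite{BGLS} proved that $\log\log\max_{|z|\le R}|f|$ eventually exceeds
$\log^{2-\eps}R$ for non-constant $f$, and constructed an example with the upper
bound $\log^{2+\eps}R$. Gl\"ucksam refined the lower bound to the order $\log^2R$
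\cite{G2}, and obtained the upper bound $\log^{3+\eps}R$ on an arbitrary free action
\cite{G1}. Corollary~\ref{cor:entire} closes both gaps: on every free action the
threshold is \eqref{eq:h}. Ivrii and Kreitner \cite{IK} recently found the same
integral in the hyperbolic disk. There $h$ bounds the logarithm of the maximum
modulus in terms of the radius, and the mechanism is different.

Several ideas below are borrowed. Forcing growth by the sub-mean value inequality at
many scales, and gluing across narrow corridors, come from \cite{BGLS}. Runge
approximation along larger and larger cells is the method of \cite{Weiss,G1}.
The passage from tightness to a coboundary is due to Moore and Schmidt \cite{MS}.
The main new points are the count of annuli in Lemma~\ref{lem:clean}, a growth
inequality for potentials whose gradient is small on most of the plane, and a
construction in which the cells need not be nested.

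\paragraph{Organization.}
Section~\ref{s:sums} defines $\zeta_\La$ when $\fc<\infty$. Section~\ref{s:clean}
contains the ergodic estimate behind the lower bound. Existence, uniqueness and
moments of the field are treated in Section~\ref{s:field}, and solutions of minimal
growth are constructed in Section~\ref{s:minimal}. Two deterministic lemmas are
proved in the appendix.

\paragraph{Notation.}
\begin{itemize}
\setlength\itemsep{-.2em}
\item $B(z,r)$ is the open disk, $B_r=B(0,r)$, $\bD=\overline B_1$, and $m$ is Lebesgue measure.
\item $\Finv$ is the $\sigma$-algebra of invariant events.
\item $\cA_rg(z)$ is the mean of $g$ over the circle of radius $r$ centered at $z$.
\item $n(r)=n_\La(\overline B_r)$ and $N_\La(R)=\int_0^Rn(t)\dd t/t$. Almost surely $0\notin\La$.
\item $\cT(R,f)=N_\La(R)+\cA_R(\log^+|f|)(0)$. This is non-decreasing in $R$.
\item $C,C_0,\dots$ are absolute constants. Constants in $O(\cdot)$ may be random.
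\end{itemize}
Sums over $\la$ run over $\La$. We use the basic facts of Nevanlinna theory
\cite{Hayman} freely. We also use that, for any $\nu$ points $\la_j$ and any $R\ge1$,
\begin{equation}\label{eq:prox}
\cA_R\Bigl(\log^+\Bigl|\sum_{j=1}^\nu\frac1{\,\cdot-\la_j}\Bigr|\Bigr)(0)\le2\log(1+C\nu).
\end{equation}
This follows from Jensen's inequality and the bound $\cA_R(|\cdot-\la|^{-1/2})(0)\le C$.

\section{Reciprocal sums and the zeta function}\label{s:sums}

By Wiener's ergodic theorem, $n(r)/(\pi r^2)\to\fc$ almost surely. In this section
we assume that $\fc<\infty$ almost surely. Then the measures
$n_R=R^{-2}\sum_\la\delta_{\la/R}$ almost surely converge vaguely to $\fc\,m$, and
$\sum_{|\la|>r}|\la|^{-3}=O(1/r)$. Put
$\Psi_\ell(R)=\sum_{1\le|\la|\le R}\la^{-\ell}$ for $\ell=1,2$.

\begin{lemma}\label{lem:sums}
As $R\to\infty$, $\Psi_2(R)$ converges in probability to a limit $\Psi_2(\infty)$.
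Moreover, for each $a\in\bC$,
\begin{equation}\label{eq:lune}
\sum_{|\la|\le R}\frac1{a-\la}-\sum_{|\la-a|\le R}\frac1{a-\la}
\longrightarrow\pi\fc\bar a\quad\text{in probability.}
\end{equation}
\end{lemma}

\begin{proof}
When $\bE[n_\La(\bD)^2]<\infty$, both limits hold in $L^2$ by
\cite[Lemmas~3.2 and 3.4]{SWY}. In general, we may condition on an invariant event
$\{\fc\le t\}$ and so assume that the intensity is finite. Write
$\La=\La'\cup\La''$, where $\La'$ consists of the points $\la$ with
$n_\La(B(\la,1))\le L$. The process $\La'$ has all moments, and the intensity
$\eta$ of $\La''$ tends to zero as $L\to\infty$. It suffices to show that the
contribution of $\La''$ is small in probability, uniformly in large $R$.

In \eqref{eq:lune}, the contribution of $\La''$ to either side has $L^1$ norm at
most $C|a|\eta$. For $\Psi_2$ we use Calder\'on's transference argument
\cite{Calderon}. The Calder\'on--Zygmund inequality \cite[Ch.~II]{Stein} gives, for
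finite positive measures $\mu$,
\[
m\Bigl\{z:\Bigl|\int_{r<|w-z|\le R}\frac{{\rm d}\mu(w)}{(w-z)^2}\Bigr|>t\Bigr\}
\le\frac{C\mu(\bC)}t .
\]
Apply this to $n_{\La''}$ restricted to $B_{S+R}$, keep only $z\in B_S$, take
expectations, and let $S\to\infty$. We get
$\bP\bigl(\bigl|\sum_{\la\in\La'',\,r<|\la|\le R}\la^{-2}\bigr|>t\bigr)\le C\eta/t$.
Hence $\Psi_2(R)$ is Cauchy in probability.
\end{proof}

We can now use the definition from \cite{SWY},
\[
\zeta_\La(z)=\sum_{|\la|<1}\frac1{z-\la}
+\sum_{|\la|\ge1}\Bigl(\frac1{z-\la}+\frac1\la+\frac z{\la^2}\Bigr)-\Psi_2(\infty)z .
\]
For $R\ge1$ it can be rewritten as
\begin{equation}\label{eq:zeta}
\zeta_\La(z)=\sum_{|\la|\le R}\frac1{z-\la}+\Psi_1(R)
+\bigl(\Psi_2(R)-\Psi_2(\infty)\bigr)z+\sum_{|\la|>R}\frac{z^2}{\la^2(z-\la)} .
\end{equation}
The last two terms tend to zero in probability, locally uniformly in $z$. This
justifies \eqref{eq:H}. Put $W(z)=\zeta_\La(z)-\pi\fc\bar z$.

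\begin{lemma}\label{lem:W}
{\rm(a)} For each $a$, the limit $b_a=\lim_R\bigl(\Psi_1(R)-\Psi_1(R)\circ T_a\bigr)$
exists in probability, and almost surely $W_\omega(\cdot+a)=W_{T_a\omega}+b_a(\omega)$.

\smallskip\noindent{\rm(b)} $\int_\bD R^{-1}|W(Rz)|\dd m(z)\to0$ in probability as $R\to\infty$.
\end{lemma}

\begin{proof}
(a) By \eqref{eq:zeta}, $\zeta_\La(z+a)-\zeta_{\La-a}(z)$ is the limit in probability of
\[
\Bigl[\sum_{|\la|\le R}\frac1{z+a-\la}-\sum_{|\la-a|\le R}\frac1{z+a-\la}\Bigr]
+\Psi_1(R)-\Psi_1(R)\circ T_a .
\]
Only $o(R^2)$ points lie in exactly one of the two disks, so the $z$-derivative of
the bracket tends to zero locally uniformly. By \eqref{eq:lune}, the bracket tends
to $\pi\fc\bar a$, and (a) follows.

(b) Fix $s\ge2$ and use \eqref{eq:zeta} with radius $sR$. For $z\in\bD$,
\[
\frac{\zeta_\La(Rz)}R=\int_{|w|\le s}\frac{{\rm d}n_R(w)}{z-w}
+\int_{1/R\le|w|\le s}\frac{{\rm d}n_R(w)}w
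+\bigl(\Psi_2(sR)-\Psi_2(\infty)\bigr)z+O(1/s),
\]
where the implied constant does not depend on $s$ or $R$. The map
$w\mapsto1/(\cdot-w)$ is continuous into $L^1(\bD)$, so the first term tends to
$\pi\fc\bar z$ in $L^1(\bD)$. The second tends to zero by vague convergence, since
the bound $n(r)=O(r^2)$, $r\ge1$, controls small $|w|$. The third tends to zero in
probability. Now let $s\to\infty$.
\end{proof}

\section{Clean annuli}\label{s:clean}

Fix $0<\delta\le\frac12$ and an event $E$ with $\bP(E\mid\Finv)\le\delta/1000$
almost surely. Consider the stationary random set $\cB=\{z:T_z\omega\in E\}$. By the
ergodic theorem, almost surely
\begin{equation}\label{eq:density}
\limsup_{r\to\infty}\frac{m(\cB\cap B_r)}{\pi r^2}\le\frac\delta{1000}.
\end{equation}
An interval $[\rho-w,\rho+w]$ with $1\le w\le\rho/2$ is called \emph{clean} if
\[
m(\cB\cap B(z,w))\le\delta w^2\qquad\text{whenever }|z|=\rho .
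\]
By \eqref{eq:density}, $[r,3r]$ is clean for all large $r$. We need many more clean
intervals than this. For $N=2^k$, let $J_k$ be the largest number of clean intervals
with disjoint interiors in $[2^{N+1},2^{2N}]$.

\begin{lemma}\label{lem:clean}
Almost surely, $\sum_k4^k/(1+J_k)<\infty$. In particular, $J_k/4^k\to\infty$.
\end{lemma}

\begin{proof}
\emph{Step 1: a dyadic grid.}
Enlarge the probability space by an independent stationary dyadic grid. This is a
nested sequence of tilings $\mathcal D_j$, $j\ge0$, by half-open squares of side
$2^j$, each uniformly shifted. Let $Q_j\in\mathcal D_j$ be the square containing
$0$, and put
\[
\bE_jY=4^{-j}\int_{Q_j}Y\circ T_x\dd m(x).
\]
The relation ``$0$ and $x$ lie in the same square of $\mathcal D_j$'' is symmetric,
so $\bE_j$ is self-adjoint in $L^2$ by stationarity. Also $\bE_j1=1$ and
$\bE_i\bE_j=\bE_{\max(i,j)}$. Thus the $\bE_j$ are orthogonal projections with
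decreasing ranges. The range of $\bE_j$ consists of the variables that do not change
when the origin moves within $Q_j$.

Call a dyadic square $Q$ \emph{heavy} if $m(\cB\cap Q)>\delta m(Q)/16$. A square of
side $s\ge2^n$ that meets $B_{2^{n+1}}$ lies in $B_{4s}$. By \eqref{eq:density}, no
such square is heavy when $n$ is large. In particular, every heavy square lies in a
maximal one. Let $s_j$ be the indicator that $Q_j$ is a maximal heavy square, and let
$\theta_j=\bE s_j$. Then $\sum_j\theta_j\le1$.

Write $5Q_n$ for the union of the $25$ squares of $\mathcal D_n$ centered around
$Q_n$, and put
\[
\sigma_{j,n}=4^{-n}\int_{5Q_n}s_j\circ T_x\dd m(x),\qquad j\le n .
\]
This variable is in the range of $\bE_n$, and
\begin{equation}\label{eq:sigma}
\bE\sigma_{j,n}=25\theta_j,\qquad \bE_i\sigma_{j,n}\le25\sigma_{j,i}\quad(i\ge n).
\end{equation}
The inequality holds because the squares $5Q$, with $Q\in\mathcal D_n$ and
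$Q\subset Q_i$, lie in $5Q_i$ and cover each point at most $25$ times.

\smallskip\noindent\emph{Step 2: one octave.}
Let $1\le l<n$, and divide $[2^n,2^{n+1}]$ into $2^l$ intervals of length
$s=2^{n-l}$. Suppose that one of them is not clean. The offending disk meets at most
four dyadic squares of side $s$, and one of these is heavy. For large $n$, its maximal
heavy ancestor $Q$ has side between $s$ and $2^n$ and lies in $5Q_n$. A square $Q$ of
side at least $s$ meets at most $4\,{\rm side}(Q)/s$ of the corresponding annuli.
There are $4^{n-j}\sigma_{j,n}$ maximal heavy squares of side $2^j$ in $5Q_n$. Hence,
almost surely, for all large $n$ and all $l$, the proportion of intervals that are not
clean is at most
\[
u_{n,l}=\min\Bigl\{1,\ 4\sum_{j=n-l}^n2^{n-j}\sigma_{j,n}\Bigr\}.
\]

\smallskip\noindent\emph{Step 3: summing over octaves.}
Let $N=2^k$, $L=2k$ and $1\le l\le L$, with $k$ large. Sums over $n$ run over
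$N<n<2N$. Let $n^*$ be the least multiple of $L$ with $n^*\ge n$, and put
\[
Z_k=\sum_{j=N-L}^{2N}\ \sum_{\substack{i\in L\bZ\\ j\le i<j+2L}}\sigma_{j,i}.
\]
Then $\bE Z_k=50\sum_{j=N-L}^{2N}\theta_j$, so $\sum_kZ_k<\infty$ almost surely.
By \eqref{eq:sigma} and summation of a geometric series,
\[
\sum_n\bE_{n^*}u_{n,l}\le100\sum_n\sum_{j=n-l}^n2^{n-j}\sigma_{j,n^*}\le200\cdot2^lZ_k .
\]
The difference $d_n=u_{n,l}-\bE_{n^*}u_{n,l}$ is bounded by one, lies in the range of
$\bE_n$, and is annihilated by $\bE_{n^*}$. So $d_n$ and $d_{n'}$ are orthogonal when
$|n-n'|\ge L$, and $\bE(\sum_nd_n)^2\le2LN$. By Chebyshev's inequality, the probability
that $\sum_nd_n>N/4$ for some $l\le L$ is at most $32L^2/N$. This is summable in $k$.
Hence, almost surely, for all large $k$ and all $l\le L$,
\[
\sum_nu_{n,l}\le200\cdot2^lZ_k+N/4 .
\]
Take the largest $l\le L$ with $200\cdot2^lZ_k\le N/4$. Step~2 then gives
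$J_k\ge2^l(N-1-N/2)\ge2^lN/4$. Either $2^l=N^2$ or $2^l>N/(1600Z_k)$. Therefore
$N^2/J_k\le4/N+6400Z_k$, which is summable.
\end{proof}

\section{The invariant field}\label{s:field}

\subsection{Existence}

\begin{theorem}\label{thm:exist}
For an arbitrary stationary point process $\La$ in $\bC$, the following are equivalent.

\smallskip\noindent{\rm(a)} $\fc<\infty$ almost surely, and
$\sup_{a\in\bC}\bP(|H_a|>t)\to0$ as $t\to\infty$.

\smallskip\noindent{\rm(b)} $\fc<\infty$ almost surely, and there is a finite random
constant $\Psi$, measurable with respect to $\La$, such that
$\zeta_\La(z)-\Psi-\pi\fc\bar z$ is stationary.

\smallskip\noindent{\rm(c)} On some probability space carrying $\La$, there is a
solution $f$ with $I(f)=\infty$ almost surely.
\end{theorem}

\begin{proof}
\underline{(a) $\Rightarrow$ (b).}
This is the coboundary criterion of \cite{MS}. We include a proof that does not use
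ergodicity. Take $\Omega$ to be the configuration space. By Lemma~\ref{lem:W}(a),
$H_{a+b}=H_a+H_b\circ T_a$. So the operators
\[
U_ag(\omega,w)=g\bigl(T_a\omega,w+H_a(\omega)\bigr)
\]
form a unitary group on $L^2(\Omega\times\bC)$. Let $g_0(\omega,w)=\mathbf 1_\bD(w)$,
and let $g$ be the element of least norm in the closed convex hull of $\{U_ag_0\}$.
It is unique, hence invariant. Every element of the hull is non-negative and satisfies
\[
\int_\bC g\dd m\le\pi\ \text{ a.s.},\qquad
\bE\int_{B_{t+1}}g\dd m\ge\pi\bigl(1-\sup_a\bP(|H_a|>t)\bigr).
\]
Thus $g(\omega,\cdot)/\pi$ is almost surely a probability density. Let $\Re Y(\omega)$
and $\Im Y(\omega)$ be the smallest medians of its two marginals. Invariance of $g$
gives $Y\circ T_a=Y+H_a$. By Lemma~\ref{lem:W}(a), the field $W-W(0)+Y$ is
stationary, so we may take $\Psi=W(0)-Y$.

\smallskip\noindent\underline{(b) $\Rightarrow$ (c).}
The function $f=\zeta_\La-\Psi$ is the logarithmic derivative of an entire function
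of order at most two, and $n(r)=O(r^2)$. The lemma on the logarithmic derivative
gives $\cT(R,f)=O(R^2)$, so $I(f)=\infty$.

\smallskip\noindent\underline{(c) $\Rightarrow$ (a).}
By Theorem~\ref{thm:unique} below, $c=\fc<\infty$ and $f-\zeta_\La$ is constant.
Hence $H_a=V(a)-V(0)$. This family is tight because $V(a)$ has the law of $V(0)$.
\end{proof}

\subsection{Uniqueness}

\begin{theorem}\label{thm:unique}
Let $f$ be a solution for an arbitrary stationary point process $\La$. Almost surely,
exactly one of the following holds.

\smallskip\noindent{\rm($\alpha$)} $c=\fc<\infty$, the function $f-\zeta_\La$ is
constant, and $\cT(R,f)=O(R^2)$.

\smallskip\noindent{\rm($\beta$)} $I(f)<\infty$.

\smallskip\noindent In particular, two solutions on the same space with $I=\infty$
almost surely differ by an $\Finv$-measurable constant.
\end{theorem}

\begin{proof}
The residues equal one, so $f=F'/F$ for an entire function $F$ with zero set $\La$.
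The function $u=\log|F|$ is subharmonic, and $|\nabla u|=|f|$. Put
$M(r)=\max_{|z|=r}u$. It is a non-decreasing convex function of $\log r$. Let $D(r)$
be its right derivative with respect to $\log r$, which is non-negative and
non-decreasing.

The absolute constant $\delta\le\frac12$ will be fixed in Step~1. Choose an invariant
random variable $K\ge1$ such that $E=\{|V(0)|>K\}$ satisfies
$\bP(E\mid\Finv)\le\delta/1000$, and define $\cB$ and $J_k$ as in
Section~\ref{s:clean}. By Fubini's theorem, almost surely
\begin{equation}\label{eq:good}
|f(z)|\le K+\pi|c||z|\qquad\text{for a.e. }z\notin\cB .
\end{equation}

\smallskip\noindent\emph{Step 1: growth across a clean annulus.}
Let $[\rho-w,\rho+w]$ be clean, and choose $z_0$ with $|z_0|=\rho$ and
$u(z_0)=M(\rho)$. The mean of $u$ over $B'=B(z_0,w/2)$ is at least $M(\rho)$. The disk
$B'$ contains a disk of radius $w/8$ lying in $B_{\rho-w/4}$, and the mean of $u$ over
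that disk is at most $M(\rho-w/4)$. Poincar\'e's inequality, Lemma~\ref{lem:grad} and
\eqref{eq:good} give
\begin{align*}
M(\rho)-M(\rho-w/4)&\le\frac Cw\int_{B'}|\nabla u|\dd m\\
&\le C(K+|c|)\rho w+C\delta^{1/3}\bigl(M(\rho+w)-M(\rho)\bigr).
\end{align*}
By convexity, the left side is at least $D(\rho-w)\,w/(4\rho)$, and
$M(\rho+w)-M(\rho)\le D(\rho+w)\,w/\rho$. Since $\rho\le2(\rho-w)$, we obtain
\[
D(\rho-w)\le C_1(K+|c|)(\rho-w)^2+C_1\delta^{1/3}D(\rho+w).
\]
Fix $\delta$ so that $C_1\delta^{1/3}\le1/36$, and put $K_1=2C_1(K+|c|)$. For every
clean interval $[r,r']$ we then have
\begin{equation}\label{eq:grow}
D(r)\ge K_1r^2\quad\Longrightarrow\quad D(r')\ge18D(r).
\end{equation}

\smallskip\noindent\emph{Step 2: if $D(r)=O(r^2)$, then $(\alpha)$ holds.}
In this case $M(r)=O(r^2)$. Jensen's formula gives $n(r)=O(r^2)$, so $\fc<\infty$.
As above, $\cT(R,f)=O(R^2)$. By Hadamard's factorization theorem,
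$f(z)=\zeta_\La(z)+\gamma z-\Psi$ for some random constants $\gamma$ and $\Psi$. Thus
\[
\frac{V(Rz)-W(Rz)}R\longrightarrow\gamma z+\pi(\fc-c)\bar z .
\]
On the other hand, $V(Rz)/R\to0$ in measure on $\Omega\times\bD$ by stationarity.
The same is true of $W(Rz)/R$ on $\{\fc<\infty\}\times\bD$, by Lemma~\ref{lem:W}(b).
Hence $\gamma=0$ and $c=\fc$ almost surely on the event under consideration.

\smallskip\noindent\emph{Step 3: otherwise $D$ grows fast.}
Suppose from now on that $\limsup D(r)/r^2=\infty$. The intervals $[r,3r]$ are clean
for all large $r$. Start from a large $r_0$ with $D(r_0)\ge K_1r_0^2$. By
\eqref{eq:grow}, $D(r)/r^2$ at least doubles at each step along $r=3^jr_0$. Since $D$
is monotone, $D(r)\ge K_1r^2$ for all large $r$. Now \eqref{eq:grow} applies to every
clean interval far from the origin, and so
\begin{equation}\label{eq:D}
D(2^{2N})\ge2^{J_k},\qquad N=2^k,\ k\text{ large}.
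\end{equation}

\smallskip\noindent\emph{Step 4: from $D$ to the characteristic.}
Put $r=2^{2N}$ and $R=2^{4N}$. We claim that, for large $k$,
\begin{equation}\label{eq:T}
\log\bigl(2+\cT(8R,f)\bigr)\ge C^{-1}\min(J_k,J_{k+1}).
\end{equation}
We may assume that $\cT(8R,f)\le2^{J_k/4}$. Then
$\nu=n(4R)\le2\cT(8R,f)\le2^{1+J_k/4}$. Write
\[
f=G+S,\qquad S(z)=\sum_{|\la|\le4R}\frac1{z-\la},
\]
where $G$ is holomorphic in $B_{4R}$. In this disk,
$u-\sum_{|\la|\le4R}\log|z-\la|$ is harmonic, and its gradient has modulus $|G|$.
Since $M(r)\ge\cA_ru(0)$,
\[
D(r)\log2\le M(2r)-\cA_ru(0)\le2r\max_{\overline B_{2r}}|G|+\nu\log3 .
\]
Recall that $J_k/N\to\infty$. By \eqref{eq:D}, the subharmonic function
$v=\log^+(2^{-J_k/2}|G|)$ therefore satisfies $\max_{\overline B_{2r}}v\ge1$ for
large $k$.

Next, $\int_{B_R}|S|\dd m\le2\pi R\nu$. So the subset of $B_R$ where
$|S|>2^{J_k/2-1}$ has area at most $8\pi R\,2^{-J_k/4}\le\delta$. By \eqref{eq:good},
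$v=0$ almost everywhere in $B_R$ outside this set and $\cB$, for large $k$. Let
$[\rho-w,\rho+w]\subset[2r,R]$ be clean. On each disk of radius $w\ge1$ centered on
$|z|=\rho$, the set $\{v>0\}$ has area at most $2\delta w^2$. The sub-mean value
inequality gives
\[
\max_{\overline B_{\rho-w}}v\le\max_{|z|=\rho}v
\le\frac{2\delta}\pi\max_{\overline B_{\rho+w}}v\le\frac12\max_{\overline B_{\rho+w}}v .
\]
There are $J_{k+1}$ such intervals with disjoint interiors. Using the Poisson formula
and \eqref{eq:prox}, we get
\[
2^{J_{k+1}}\le\max_{\overline B_R}v\le3\cA_{2R}(\log^+|G|)(0)
\le C\bigl(1+\cT(8R,f)\bigr).
\]
This proves \eqref{eq:T}.

By Lemma~\ref{lem:clean} and \eqref{eq:T},
\[
\sum_k\frac{4^k}{\log\bigl(2+\cT(2^{4\cdot2^k+3},f)\bigr)}<\infty .
\]
Since $\cT$ is monotone, $I(f)<\infty$, which is ($\beta$). The two alternatives
clearly exclude each other. Finally, the difference of two solutions satisfying
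($\alpha$) is a stationary constant function, so it is invariant.
\end{proof}

\begin{remark}
By monotonicity, $I(f)<\infty$ implies $\log\cT(R,f)/\log^2R\to\infty$. If
$\fc<\infty$ and $\bE\log^+|V(0)|<\infty$, then Fatou's lemma gives
$\cT(R,f)=O(R^2)$ along a sequence, so ($\alpha$) holds. This covers the hypotheses of
the uniqueness theorem \cite[Theorem~5.4]{SWY}, since averaging against a radial test
function changes $V(0)$ by a local sum with finite mean.
\end{remark}

\subsection{Moments}

\begin{theorem}\label{thm:Lp}
Let $1\le p<\infty$ and $\bE[n_\La(\bD)^p]<\infty$. The following are equivalent.

\smallskip\noindent{\rm(a)} $\liminf_{R\to\infty}\|\Psi_1(R)\|_{L^p}<\infty$.

\smallskip\noindent{\rm(b)} $\Psi_1(R)$ converges in $L^p$.

\smallskip\noindent{\rm(c)} $\zeta_\La(z)-\Psi-\pi\fc\bar z$ is stationary for some
$\Psi\in L^p$.
\end{theorem}

For $p=2$, these conditions are equivalent to \eqref{eq:SC} by \cite[Theorem~5.1]{SWY}.

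\begin{proof}
We use the mean ergodic theorem for circles: if $Y\in L^p$, the mean of $Y\circ T_z$
over $|z|=R$ tends to $\bE[Y\mid\Finv]$ in $L^p$. In $L^2$ this follows from the
spectral theorem, because the Fourier transform of normalized arc length tends to
zero boundedly off the origin. The general case follows by approximation with bounded
variables. The implication (b) $\Rightarrow$ (a) is trivial.

\smallskip\noindent\underline{(a) $\Rightarrow$ (c).}
By Lemma~\ref{lem:W}(a) and Fatou's lemma, $\beta=\sup_a\|b_a\|_{L^p}$ is finite. So
the family $H_a=b_a+W(0)\circ T_a-W(0)$ is tight, and Theorem~\ref{thm:exist} provides
$\Psi$. Stationarity of $W-\Psi$ means that $b_a=\Psi-\Psi\circ T_a$. Subtracting an
invariant constant, we may assume that $\Re\Psi$ and $\Im\Psi$ have conditional median
zero given $\Finv$.

Let $Y$ be either of these, truncated to $[-t,t]$, and let $Y'=\bE[Y\mid\Finv]$. Then
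$\|Y-Y\circ T_a\|_{L^p}\le\beta$ for all $a$, and averaging gives
$\|Y-Y'\|_{L^p}\le\beta$. Since the conditional median of $Y$ is zero,
$|Y'|\le2\,\bE[\,|Y-Y'|\mid\Finv]$. Thus $\|Y\|_{L^p}\le3\beta$, and we let $t\to\infty$.

\smallskip\noindent\underline{(c) $\Rightarrow$ (b).}
Put $V=W-\Psi$. Termwise integration gives
\begin{equation}\label{eq:circle}
\cA_RV(0)=\Psi_1(R)-\Psi,\qquad R\ge1 .
\end{equation}
In particular, $\cA_1V(z)=-\Psi\circ T_z$. So $\cA_R\cA_1V(0)$ converges in $L^p$.
It remains to treat
\[
X(z)=V(z)-\cA_1V(z)=\sum_{|\la-z|<1}\frac1{z-\la}.
\]
Since $X(0)\in L^1$, the means $\cA_RX(0)$ converge in $L^1$. Moreover,
\[
\cA_RX(0)=\sum_\la(\kappa_R-\cA_1\kappa_R)(\la),\qquad
\kappa_R(\la)=-\la^{-1}\mathbf 1_{\{|\la|>R\}} .
\]
The summand is at most $2/R$ in modulus and vanishes unless $\bigl||\la|-R\bigr|\le1$.
So $|\cA_RX(0)|$ is bounded by a constant times an average of translates of $n(2)$.
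Its $p$-th powers are therefore uniformly integrable, and it converges in $L^p$.
\end{proof}

\subsection{Examples}\label{s:examples}

\paragraph{The Poisson process.}
The points with $1\le|\la|\le|a|/2$ contribute to $H_a$ a compound Poisson variable,
independent of the remaining contribution. Its jumps are bounded by $2$, and its
variance is at least a constant times $\log|a|$. By the central limit theorem,
$(H_a)$ is not tight.

\paragraph{A lattice with displaced columns.}
Let $(X_j)_{j\in\bZ}$ be a stationary ergodic real sequence with
$|X_{j+1}-X_j|\le\frac12$, and let $U$ be independent and uniform in the unit square.
Put $\la_j=j+X_j+U$ and $\La=\{\la_j+{\rm i}l:j,l\in\bZ\}$. This is an ergodic,
$\frac12$-separated process of intensity one. Write $x=\Re z$ and $x_j=\Re\la_j$, and
define $j(x)$ by $x_{j(x)}\le x<x_{j(x)+1}$. The field
\[
V(z)=\pi\sum_j\bigl[\coth\pi(z-\la_j)-\operatorname{sgn}(x-x_j)\bigr]
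+2\pi(x_{j(x)}-x)-2\pi X_{j(x)}
\]
is stationary. The last two terms add up to $2\pi(j(x)-x+\Re U)$, so the jumps cancel,
and $V+\pi\bar z$ is a solution of finite order. Hence the conditions of
Theorem~\ref{thm:exist} always hold.

We have $|V(z)+2\pi X_{j(x)}|\le C+C/\operatorname{dist}(z,\La)$. The law of $X_{j(0)}$
is the law of $X_0$ weighted by $x_1-x_0\in[\frac12,\frac32]$. It follows that
$\Psi=-\cA_1V(0)$ lies in $L^p$ if and only if $X_0$ does. By uniqueness and
ergodicity, any other choice of $\Psi$ differs by a deterministic constant.

Now let $X_j$ be half the distance from $j$ to a stationary renewal set in $\bZ$ whose
gaps have tails of order $t^{-1-\alpha}$. Then $\bP(X_0>t)\asymp t^{-\alpha}$. For
$1<\alpha<2$, the field is integrable but \eqref{eq:SC} fails. For $\alpha=1$, we have
$\Psi\in L^p$ for all $p<1$, while $X_0\ge0$ has infinite mean. Then \eqref{eq:circle}
and the mean ergodic theorem, applied to truncations of $X_{j(0)}$, give
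$\Re\Psi_1(R)\to-\infty$ in probability. So Theorem~\ref{thm:Lp} fails for every $p<1$.

\section{Solutions of minimal growth}\label{s:minimal}

In this section the action is assumed to be free. This holds on the configuration
space of a non-periodic process. It can always be arranged by adjoining an independent
Poisson process. Throughout, $h\colon[1,\infty)\to[1,\infty)$ is non-decreasing.

\begin{theorem}\label{thm:construct}
Suppose that $\log^+\log^+n(R)=O(\log^2R)$ almost surely, which holds in particular when
$\fc<\infty$. Let $c$ be any invariant real random variable, and let $h$ satisfy
\eqref{eq:h}. Then there is a solution with background density $c$ such that, almost surely,
\[
\cT(R,f)\le N_\La(R)+\exp\bigl(O(h(\log R))\bigr).
\]
\end{theorem}

\begin{proof}
\emph{Step 1: parameters.}
By \eqref{eq:h}, the sequence $\beta_k=4^k/h(2^k)$, $k\ge0$, is summable. So is
$\gamma_k=\sum_j2^{-|j-k|}\beta_j\ge\beta_k$, and
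$\frac12\le\gamma_{k+1}/\gamma_k\le2$. Put $\eps_0=\frac14$, and
$\eps_n=\min(\frac14,2^{-k}\gamma_k)$ for $2^k\le n<2^{k+1}$. Then
$\sum_n\eps_n<\infty$ and $\inf_{n\ge1}n^2\eps_n>0$. With an absolute constant $C_0$
to be chosen, define
\[
M_0=1,\qquad M_{n+1}=M_ne^{C_0/\eps_n}.
\]
The sequence $4^k/\gamma_k$ grows by a factor between $2$ and $8$ at each step, and is
at most $h(2^k)$. This gives the first of the relations
\begin{equation}\label{eq:Mn}
\log M_n=O\bigl(h(n/4)\bigr),\qquad n^{-2}\log M_n\to\infty .
\end{equation}
The second follows from the Cauchy--Schwarz inequality over $n/2\le j<n$ and the
summability of $\eps_j$.

For each $n\ge0$ there is an equivariant Borel set $X_n\subset\bC$ whose points are at
least $2^n$ apart, and such that every point of $\bC$ is within distance $2^n$ of
$X_n$. This is the existence of maximal lacunary cross-sections for free actions; see
\cite[Corollary~1.2]{Kechris} and \cite[Theorem~2.4]{Slutsky}. We need no compatibility
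between different $n$. For $q\in X_n$, put
\[
S_{n,q}(z)=\sum_{|\la-q|<3\cdot2^n}\frac1{z-\la}-\pi c(\bar z-\bar q).
\]

\smallskip\noindent\emph{Step 2: the induction.}
We construct polynomials $P_{n,q}$, $q\in X_n$, with
\begin{equation}\label{eq:P}
|P_{n,q}|\le e^{M_n}\quad\text{on }\overline B(q,2^{n+1}),
\end{equation}
and put $V_{n,q}=S_{n,q}+P_{n,q}$. Start with $P_{0,q}=0$. Write $s=2^n$, and let
$p\in X_{n+1}$. Call $p$ \emph{admissible} if $n_\La(B(p,6s))+10|c|s\le e^{M_n}$. If $p$
is not admissible, put $P_{n+1,p}=0$.

Suppose that $p$ is admissible. The set $X_{n,p}=X_n\cap\overline B(p,3s)$ has at most
$49$ points. For $q\in X_{n,p}$, the function
\[
G_q=V_{n,q}-S_{n+1,p}
=P_{n,q}+\pi c(\bar q-\bar p)-\sum_{\la\in B(p,6s)\setminus B(q,3s)}\frac1{z-\la}
\]
is holomorphic in $B(q,3s)$ and bounded by $2e^{M_n}$ on $\overline B(q,2s)$. Let
$\widetilde G_q$ be its Taylor polynomial at $q$ of degree $\lceil3M_n\rceil$. Cauchy's
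estimates give
\begin{equation}\label{eq:Taylor}
|\widetilde G_q-G_q|\le2e^{-M_n}\ \text{ on }\overline B(q,s),\qquad
|\widetilde G_q|\le10e^{5M_n}\ \text{ on }\overline B(q,7s).
\end{equation}

Let $\Theta_n$ be the polynomial of Lemma~\ref{lem:poly} with $\eps=\eps_n$ and
$M=6M_n$. For distinct $q,q'\in X_{n,p}$, put
\[
\ell_{q,q'}(z)=\frac1{10s}\Bigl(z-\frac{q+q'}2\Bigr)\frac{\overline{q-q'}}{|q-q'|}.
\]
Then $10s\Re\ell_{q,q'}$ is the signed distance to the bisector of $q$ and $q'$,
positive on the side of $q$. Also $|\ell_{q,q'}|\le1$ on $\overline B(p,4s)$. Define
\[
P_{n+1,p}=\sum_{q\in X_{n,p}}\widetilde G_q\prod_{q'\in X_{n,p}\setminus\{q\}}
\Theta_n\circ\ell_{q,q'} .
\]
By \eqref{eq:Taylor} and Lemma~\ref{lem:poly}, the bound \eqref{eq:P} holds at level
$n+1$ if $C_0$ is large enough. The construction is measurable and commutes with
translations.

Let $z\in\overline B(p,2s)$ be at distance at least $10\eps_ns$ from all these
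bisectors. The point $q_n(z)$ of $X_n$ nearest to $z$ belongs to $X_{n,p}$. At $z$, each
product above is within $Ce^{-6M_n}$ of $\mathbf 1_{\{q=q_n(z)\}}$. With
\eqref{eq:Taylor}, this yields
\begin{equation}\label{eq:step}
\bigl|V_{n+1,p}(z)-V_{n,q_n(z)}(z)\bigr|\le Ce^{-M_n}.
\end{equation}

\smallskip\noindent\emph{Step 3: the limit.}
Let $\mathcal E_n$ be the set of points $z$ such that the bisector of two points of
$X_n\cap B(z,6\cdot2^n)$ passes within distance $11\eps_n2^n$ of $z$. In any disk of
radius $2^n$, this set is covered by a bounded number of strips of width
$22\eps_n2^n$. By stationarity, $\bP(0\in\mathcal E_n)\le C\eps_n$. So almost surely
$0\notin\mathcal E_n$ for all large $n$.

Write $q_n=q_n(0)$. For large $n$ we have $2^{n/2}\le\eps_n2^n$, so $q_n(z)=q_n$
throughout $\overline B_{2^{n/2}}$. By \eqref{eq:Mn} and the hypothesis on $n(R)$, the
point $q_{n+1}$ is admissible for large $n$. Thus \eqref{eq:step} gives
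\[
|V_{n+1,q_{n+1}}-V_{n,q_n}|\le Ce^{-M_n}\quad\text{on }\overline B_{2^{n/2}},
\]
where the difference is holomorphic. Hence $V=\lim_nV_{n,q_n}$ exists, and
$f=V+\pi c\bar z$ is meromorphic with the required poles and residues. For each fixed
$a$, we have $q_n(a)=q_n$ for all large $n$. So moving the origin to $a$ does not
change the limit, and $V$ is stationary.

Finally, let $R$ be large and $n=\lceil2\log_2R\rceil$. On $\overline B_R$,
\[
f(z)=\sum_{|\la-q_n|<3\cdot2^n}\frac1{z-\la}+\pi c\bar q_n+P_{n,q_n}(z)+O(1).
\]
The sum has at most $e^{M_n}$ terms. By \eqref{eq:prox} and \eqref{eq:P},
$\cA_R(\log^+|f|)(0)=O(M_n)$. Since $n/4\le\log R$, the theorem follows from
\eqref{eq:Mn}.
\end{proof}

\begin{corollary}\label{cor:exact}
Suppose that $\fc<\infty$ almost surely and that $(H_a)$ is not tight. A solution with
$\log(2+\cT(R,f))=O(h(\log R))$ almost surely exists if and only if \eqref{eq:h} holds.
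\end{corollary}

\begin{proof}
If \eqref{eq:h} holds, then $h(t)/t^2\to\infty$, while $N_\La(R)=O(R^2)$. So
Theorem~\ref{thm:construct} applies. If \eqref{eq:h} fails, such a solution has
$I(f)=\infty$, which contradicts Theorem~\ref{thm:exist}.
\end{proof}

\begin{corollary}\label{cor:entire}
Consider any free probability-preserving Borel action of $\bC$. It carries a stationary,
almost surely non-constant entire function $g$ with
\[
\log^+\log^+\max_{|z|\le R}|g(z)|=O\bigl(h(\log R)\bigr)\quad\text{almost surely}
\]
if and only if \eqref{eq:h} holds.
\end{corollary}

\begin{proof}
A stationary entire function $g$ is a solution for $\La=\emptyset$ with $c=0$. Here
$\zeta_\La=0$. By Theorem~\ref{thm:unique}, $I(g)<\infty$ almost surely on the event
that $g$ is non-constant. Since $\cT(R,g)\le\log^+\max_{|z|\le R}|g|$, condition
\eqref{eq:h} is necessary.

Conversely, apply Theorem~\ref{thm:construct} with $\La=\emptyset$, $c=1$, and
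$h(\max(1,t/2))$ in place of $h(t)$. We get an entire function $f$ with
$f-\pi\bar z$ stationary. Then $g=f'$ is stationary, and
$\log^+\max_{|z|\le R}|g|\le3\cT(4R,f)$ gives the required bound. Since $c\ne\fc=0$,
Theorem~\ref{thm:unique} shows that $I(f)<\infty$ almost surely. So $f$ is not a
polynomial, and $g$ is not constant.
\end{proof}

\appendix
\section{Two deterministic estimates}

Both lemmas are of a standard kind. We prove the versions used above.

\begin{lemma}\label{lem:grad}
Let $u$ be subharmonic near $\overline B(z_0,w)$, with $u(z_0)>-\infty$ and
$u\le u(z_0)+A$ on this disk. Suppose that $|\nabla u|\le L$ on the disk outside a set
of area at most $\delta w^2$. Then
\[
\frac1{w^2}\int_{B(z_0,w/2)}|\nabla u|\dd m\le L+C\delta^{1/3}\frac Aw .
\]
\end{lemma}

\begin{proof}
By scaling, assume that $z_0=0$ and $w=1$. The function $v=u(0)+A-u$ is non-negative
and superharmonic. By the Riesz decomposition, $v=v_0+\int g(\cdot,\xi)\dd\mu(\xi)$,
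where $v_0\ge0$ is harmonic, $g$ is the Green function of the disk, and
\[
v_0(0)+\int\log\frac1{|\xi|}\dd\mu(\xi)=A .
\]
On $B_{1/2}$, Harnack's inequality gives $|\nabla v_0|\le Cv_0(0)$. We also have
$\|\nabla g(\cdot,\xi)\|_{L^{3/2}(B_{1/2})}\le C\log(1/|\xi|)$. For $|\xi|\ge\frac34$
this again follows from Harnack's inequality. For $|\xi|<\frac34$ it follows from
$|\nabla g(z,\xi)|\le C/|z-\xi|$. Thus $\|\nabla u\|_{L^{3/2}(B_{1/2})}\le CA$. Now
apply H\"older's inequality on the exceptional set.
\end{proof}

\begin{lemma}\label{lem:poly}
For $0<\eps\le\frac14$ and $M\ge1$, there is a polynomial $\Theta$ such that
\[
\bigl|\Theta-\mathbf 1_{\{\Re z>0\}}\bigr|\le e^{-M}
\quad\text{on }K=\{z\in\bD:|\Re z|\ge\eps\},
\]
and $|\Theta|\le\exp(Me^{C/\eps})$ on $\bD$.
\end{lemma}

\begin{proof}
Let $\mu$ be a complex measure on $K$, of total variation at most one, that annihilates
the polynomials of degree at most $d$. Its Cauchy transform
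$g(w)=\int(w-z)^{-1}\dd\mu(z)$ satisfies $|g|\le2^{-d}$ for $|w|\ge2$.

Write $w=x+{\rm i}y$. On the rectangle $|x|\le\eps/2$, $|y|\le2$, the subharmonic
function $\log(\eps|g|/2)$ is non-positive, and it is at most $-d\log2$ on the
horizontal sides. By the maximum principle it is bounded above by
\[
-d\log2\cdot\frac{\cos(\pi x/\eps)\cosh(\pi y/\eps)}{\cosh(2\pi/\eps)} .
\]
Hence $|g|\le(2/\eps)\exp(-de^{-2\pi/\eps}\log2)$ on the boundary of the half-disk
$\{|w|<2,\ x>0\}$. Integrating $g$ over this boundary gives
\[
|\mu(K\cap\{\Re z>0\})|\le\frac4\eps\exp\bigl(-de^{-2\pi/\eps}\log2\bigr).
\]
The right side is at most $e^{-M}$ for some $d\le Me^{C/\eps}$. By the Hahn--Banach
theorem, some polynomial $\Theta$ of degree at most $d$ has the first property. It is
bounded by $2$ on $B(\frac12,\frac14)\subset K$. Bernstein's inequality then gives
$|\Theta|\le2\cdot6^d$ on $\bD$.
\end{proof}

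\end{document}
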